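# The log-log law for the derivative nonlinear Schrödinger equation on the half-line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $iq_t+q_{xx}=i(|q|^2q)_x$ on the half-line with $q(0,t)=0$, for $H^1$ initial data of mass less than $4\pi$. The Fokas method produces a solution as long as the global relation can be satisfied. We determine how this breaks down. Every nonzero solution of nonpositive energy has a finite lifespan $T$, and every solution with a finite lifespan, whatever its energy, satisfies
$$\|q_x(\cdot,t)\|_{L^2}^2\sim \frac{5\log|\log(T-t)|}{T-t},\qquad t\uparrow T.$$
We also find the exact rate at which the Neumann value ceases to be square integrable. The singularity is caused by a single zero of the spectral function $a$ escaping to infinity, which corresponds to a soliton collapsing onto the boundary. The proof combines the global relation with a monotonicity formula built from a parabolic cylinder function.

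## 1 Introduction

The derivative nonlinear Schrödinger (DNLS) equation
$$iq_t+q_{xx}=i(|q|^2q)_x \tag{1.1}$$
describes Alfvén waves in a magnetized plasma [1] and is integrable [2]. Lenells [3] applied the method of Fokas [4] to (1.1) on the half-line $x>0$. His main theorem constructs a solution from $q_0(x)=q(x,0)$, $g_0(t)=q(0,t)$, and $g_1(t)=q_x(0,t)$, under the hypothesis that their spectral functions satisfy the global relation. This relation was later reduced to nonlinear integral equations for $g_1$ [5], and long-time asymptotics were derived for Schwartz class boundary values [6]. These results do not say for how long a suitable $g_1$ exists when only $q_0$ and $g_0$ are prescribed.

The Dirichlet problem is locally well-posed in $H^1$, and globally so for small data [7]. On the line all solutions are global [8, 9], but the boundary changes this. Wu [10] proved that if $g_0=0$, $q_0\in H^2$, $xq_0\in L^2$, and the energy is negative, then the lifespan $T$ is finite and $\|q_x\|_{L^2}\geq C(T-t)^{-1/2}$. See [11, 12] for related virial arguments on an interval and with Robin conditions. To our knowledge, no upper bound on the blow-up rate has been obtained for any solution of this problem.

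In this paper we take $g_0=0$ and find the rate of every finite-time blow-up solution of mass $\|q_0\|_{L^2}^2<4\pi$. Theorem 5.1 shows that
$$\|q_x(\cdot,t)\|_{L^2}^2\sim\frac{5\log|\log(T-t)|}{T-t},\qquad \int_0^t|g_1|^2dt'\sim\sqrt{\frac{8\log|\log(T-t)|}{\pi(T-t)}}. \tag{1.2}$$
It also gives the shape and position of the singularity. In the same mass range it extends Wu's criterion to all nonzero $H^1$ data of nonpositive energy, with no weight. We do not treat $g_0\neq0$ or larger masses, and we do not decide which data of positive energy blow up.

For the mass-critical NLS equation, a log-log law was predicted from a tunneling argument [13, 14] and proved near the ground state by Perelman [15] and by Merle and Raphaël [16]. A log-log lower bound for radial solutions of any mass is given in [17]. The same tunneling is at work here, but there are three differences.

(i) The result covers all masses up to twice the mass $2\pi$ of the standing soliton. This is possible because a Bäcklund transformation removes the soliton exactly. The transformation is that of [18], which was used for a priori bounds on the line in [8, 19].

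(ii) There is only one finite-time blow-up rate. The faster solutions that exist for NLS [20] have no counterpart in this mass range.

(iii) We use neither approximate self-similar profiles nor a spectral property of the linearized operator. The global relation gives the motion of the soliton. The tunneling rate comes from a localized virial identity, in the spirit of [21], with a Carleman-type weight.

Section 2 contains the spectral analysis. Section 3 follows a zero of $a$ in time. The monotonicity formula is derived in section 4, and the main theorem is stated and proved in section 5. Two computations are placed in the appendices.

## 2 Spectral analysis

We fix $\delta\in(0,1/2)$ and consider $q_0\in H_0^1(\mathbb R^+)$ with $0<\|q_0\|^2\le4\pi-4\delta$, where $\|\cdot\|$ is the $L^2$ norm. Constants $C$, and those implied by $O$, $\lesssim$, $\asymp$, depend only on $\delta$. We write $g=g_1$ and $E_+=\max(E,0)$. Equation (1.1) is invariant under $q\mapsto\sqrt\kappa\,q(\kappa x,\kappa^2t)$, and we use this scaling to normalize.

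### 2.1 Conservation laws

By [7, Theorems 1.2 and 1.3, Section 4], the problem with $q(0,t)=0$ has a unique maximal solution $q\in C([0,T);H^1_0)$. It depends continuously on $q_0$, preserves $H^2$ regularity, and satisfies $\|q_x\|\to\infty$ if $T<\infty$.

Put $u=q\exp(-\frac{3i}4\int_0^x|q|^2)$ and
$$\rho=|u|^2,\qquad j=\operatorname{Im}(\bar uu_x),\qquad p=j+\tfrac14\rho^2,\qquad e=|u_x|^2-\tfrac1{16}\rho^3 .$$
Then $iu_t+u_{xx}+(j+\frac3{16}\rho^2)u=0$, so that (cf. [10])
$$\rho_t+2j_x=0,\qquad p_t+(2e-\tfrac12\rho_{xx})_x=0. \tag{2.1}$$
The mass $M=\int\rho$ and the energy $E=\int e$ are conserved, and the momentum $P=\int p$ obeys
$$\dot P=|g|^2. \tag{2.2}$$

Such identities are derived for $H^2$ solutions and extend in integrated form to $H^1$ solutions by approximation. The Neumann values converge in $L^2_{\rm loc}[0,T)$ in this process, and their limit defines $g$. Indeed, a difference $f$ of two approximating solutions solves $if_t+f_{xx}=F$ with $F\to0$ in $L^2$, and
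$$\tfrac d{dt}\operatorname{Im}\textstyle\int\bar ff_x=|f_x(0,t)|^2+2\operatorname{Re}\int\bar Ff_x.$$

We use the sharp Gagliardo–Nirenberg inequalities [22, 23] on $H^1(\mathbb R)$:
$$\tfrac1{16}\|f\|_{L^6}^6\le\Big(\frac{\|f\|^2}{2\pi}\Big)^2\|f'\|^2,\qquad \|f\|_{L^6}^{18}\le\frac{27}{4\pi^2}\|f\|_{L^4}^{16}\|f'\|^2. \tag{2.3}$$
The second one implies $\frac1{16}\|f\|_{L^6}^6-\|f'\|^2\le\|f\|_{L^4}^8/64\pi$. Taking $f=|u|$ gives
$$\Big(\int j\Big)^2\le M\big(\|u_x\|^2-\||u|_x\|^2\big)\le M\Big(E+\frac1{64\pi}\Big(\int\rho^2\Big)^2\Big).$$
Hence $P\geq\frac14(1-\sqrt{M/4\pi})\int\rho^2-\sqrt{ME_+}$. Since (2.3) also gives $\|u_x\|\lesssim\int\rho^2+\sqrt{E_+}$, we recover the bound of [24]:
$$|P|\lesssim\|u_x\|\asymp\|q_x\|\lesssim P_++\sqrt{E_+}. \tag{2.4}$$

### 2.2 The global relation

The $x$-part of the Lax pair is
$$\psi_1'+i\zeta^2\psi_1=\zeta q\psi_2,\qquad \psi_2'-i\zeta^2\psi_2=\zeta\bar q\psi_1.$$
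Set $k=2\zeta^2$, with $\zeta$ in the first quadrant, and $\psi=e^{ikx/2}(\zeta\mu_1,\mu_2)$. The Jost solution is defined by
$$\mu_1'+ik\mu_1=q\mu_2,\qquad \mu_2'=\tfrac k2\bar q\mu_1,\qquad (\mu_1,\mu_2)\to(0,1)\ \text{ as }x\to\infty. \tag{2.5}$$
Eliminating $\mu_1$ gives a Volterra equation, from which $|\mu_2|\le\exp(|k|M/(2\operatorname{Im}k))$ and $\mu_1\in H^1$. The solution is analytic for $\operatorname{Im}k>0$ and depends smoothly on $q\in L^2$. Define
$$a(k,t)=\mu_2|_{x=0},\qquad b(k,t)=\mu_1|_{x=0},\qquad r=b/a.$$
Up to unimodular factors independent of $k$, the functions $a$ and $\zeta b$ are the spectral functions of [3] for the potential $q(\cdot,t)$.

The function $e^{ik^2t/2}\psi$ solves the $t$-part of the Lax pair [3, (2.1)]. Evaluation at $x=0$ gives the global relation in differential form:
$$b_t+ik^2b=iga,\qquad a_t=-\tfrac{ik}2\bar gb.$$
Consequently,
$$r_t+ik^2r=ig+\tfrac{ik}2\bar g\,r^2. \tag{2.6}$$

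### 2.3 Removal of a zero

Fix $k=v+i\kappa=|k|e^{i\varphi}$ with $0<\varphi<\pi$. In terms of the Jost solution at $k$, define
$$d=\zeta|\psi_1|^2-\bar\zeta|\psi_2|^2,\qquad \theta=\arg d,\qquad \xi=|k|e^{2i\theta},\qquad \sigma=\operatorname{Im}\xi,$$
$$S=2\kappa\psi_1\bar\psi_2/\bar d,\qquad w=q-S,\qquad \alpha+i\beta=\bar Sw .$$

**Lemma 2.1.** *We have $\varphi/2\le\theta\le\pi-\varphi/2=\theta(\infty)$ and*
$$4\theta'=|q|^2-|w|^2,\qquad |S|^2=4(v-\operatorname{Re}\xi),\qquad iS'=\xi q-\bar\xi w-2\theta'S. \tag{2.7}$$
*Where $S\neq0$, the function $y=\log|\psi_1/\psi_2|$ satisfies*
$$e^{2y}=\frac{\sin(\theta+\varphi/2)}{\sin(\theta-\varphi/2)},\qquad |S|^2=\frac{4\kappa^2}{|k|\cosh2y-v},\qquad y'=-\kappa-\frac{2\kappa\alpha}{|S|^2}. \tag{2.8}$$

*Proof.* The algebraic statements follow from $\kappa|\psi_1|^2=2\operatorname{Im}(\zeta d)$ and $\kappa|\psi_2|^2=2\operatorname{Im}(\bar\zeta d)$. These also give $\kappa(\bar\zeta|\psi_1|^2+\zeta|\psi_2|^2)=-i(\xi-v)\bar d$. The $x$-part then yields
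$$\bar d'/\bar d=-i(\xi-v)-\tfrac i2\bar qS,\qquad S'=-ivS-2i(\xi-v)q-S\bar d'/\bar d .$$
The imaginary part of the first equation is the formula for $\theta'$, and the second equation becomes the formula for $S'$. Differentiating the expression for $e^{2y}$ gives $y'$. $\square$

Now suppose that $a(k_0)=0$, and form these quantities at $k_0=v+i\kappa$. Then $\theta(0)=\varphi/2$, $S(0)=0$, $\xi(0)=k_0$, and $\xi(\infty)=\bar k_0$. With $\vartheta=\theta-\theta(0)$, the Bäcklund transform of $q$ is
$$\tilde q=e^{-4i\vartheta}w\in H^1_0.$$
Quantities associated with $\tilde q$ carry a tilde. If $\mu$ solves the system in (2.5) at $k$, substitution of (2.7) shows that
$$\Big(e^{-2i\vartheta}\big[(k-\xi)\mu_1+iS\mu_2\big],\ e^{2i\vartheta}\big[(k-\bar\xi)\mu_2-\tfrac{ik}2\bar S\mu_1\big]\Big)$$
solves it with potential $\tilde q$. Evaluating at $0$ and $\infty$, we find
$$r=\frac{k-\bar k_0}{k-k_0}\,\tilde r,\qquad |a|=\Big|\frac{k-k_0}{k-\bar k_0}\Big|\,|\tilde a|,\qquad |b|=|\tilde b|. \tag{2.9}$$

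For $\Sigma=S\exp(-\frac{3i}4\int_0^x\rho)$, equations (2.7) give
$$u=\Sigma+e^{i\vartheta}\tilde u,\qquad \Sigma'=(\sigma-i\chi)\Sigma+2\sigma e^{i\vartheta}\tilde u,\qquad \chi=v+\tfrac12\alpha+\tfrac34\tilde\rho. \tag{2.10}$$
In appendix A we deduce that
$$p-\tilde p=(\beta-2\sigma)',\qquad e-\tilde e=\big[(\alpha+\tilde\rho)(2\sigma-\tfrac12\beta)+\tfrac12\sigma|S|^2+2v(\sigma-\beta)\big]'. \tag{2.11}$$
Since $\sigma$ runs from $\kappa$ to $-\kappa$, integration yields
$$M=\tilde M+4(\pi-\varphi),\qquad P=\tilde P+4\kappa,\qquad E=\tilde E-4v\kappa. \tag{2.12}$$

## 3 The spectral functions

### 3.1 The distinguished zero

Call $q$ *admissible* if $P>0$ and $E\le\epsilon_0P^2$, where $\epsilon_0=\epsilon_0(\delta)>0$ is small. Let
$$\Gamma=\{k\neq0:\ \delta/2\le\arg k\le\pi/2+\delta/2\}.$$

**Proposition 3.1.** *If $q$ is admissible, then $a$ has exactly one zero $k_0=v+i\kappa$ in $\Gamma$. It is simple, $\delta\le\arg k_0\le\pi/2+\delta/4$, and $\kappa\asymp P$. Write*
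$$r(k)=\frac c{k^2-k_0^2}+\omega(k),\qquad \omega_0=\omega(k_0),$$
*with $\omega$ analytic on $\Gamma$, and set*
$$\eta=\frac{|c|}{\kappa^{3/2}},\quad N^2=\frac{\tilde E+|E|}{\kappa^2},\quad H=4v\kappa-\frac{|c|^2}{4\kappa}+\kappa\operatorname{Re}(\bar c\omega_0),\quad R=\frac{|H|+|E|}{\kappa^2}.$$
*After scaling to $\kappa=1$, the following hold.*

*(i) $0<\eta\lesssim N\lesssim1$, $|v|\le N^2$, $|P-4|\lesssim N$, and $N^2\asymp\eta^2+R$. On each fixed compact subset of $\Gamma$, $|\omega|\lesssim N$.*

*(ii) If $N$ is small enough, then $f=\tilde u-cxe^{-x}$ satisfies*
$$\|f'\|^2+|E|\lesssim H+2E_++C\eta^4,\qquad |\omega_0|\lesssim\|f'\|+N^3,$$
*and $H+2E_++\frac14\eta^2\asymp N^2$.*

The numbers $\eta,N,R$ are scale invariant. Roughly, $\eta$ is the size of the soliton's tail at the boundary, and $H+E$ is the energy of the radiation.

*Proof.* We use the trace formulas of [8, Section 2.1], applied to $\bar q$ with spectral variable $-\bar k/2$. For $q$ in a dense subset of $\mathcal S(\mathbb R)$, the function $a=\mu_2|_{x=-\infty}$ has finitely many zeros $k_l=|k_l|e^{i\varphi_l}$, and there is a function $\mathfrak m\geq0$ such that
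$$M=4\sum(\pi-\varphi_l)+\int\mathfrak m,\quad P=4\sum\operatorname{Im}k_l-\int s\,\mathfrak m(s)ds,\quad E=-2\sum\operatorname{Im}k_l^2+\int s^2\mathfrak m(s)ds.$$
Moreover, $a$ is jointly continuous in $k$ and $q\in L^2(\mathbb R)$ [8, Proposition 2.1].

Extend our $q$ by zero and approximate it in $H^1(\mathbb R)$ by such functions. By the formula for $M$, an approximant has at most one zero with $\varphi_l\le\pi/2+\delta/4$, and all its zeros have $\varphi_l\geq\delta/2$. Every zero with $\varphi_l>\pi/2+\delta/4$ satisfies
$$(\operatorname{Im}k_l)^2\lesssim(\pi-\varphi_l)(-\operatorname{Im}k_l^2).$$
If all zeros were of the latter kind, the Cauchy–Schwarz inequality would give $P^2\lesssim E$, contrary to admissibility. So there is one zero $v+i\kappa$ of the former kind. The same inequality gives $(P-4\kappa)^2\lesssim E+4v\kappa$, whence $P\lesssim\kappa$.

Young's inequality applied to the eigenfunction gives $\kappa^2\le2|k_0|\|q\|_{L^\infty}^2$, so $\kappa\lesssim P$ by (2.4). Passing to the limit, we obtain a zero $k_0$ for $q$ itself. By (2.12), $\arg k_0\geq\delta$ and $\tilde M\le2\pi-3\delta$.

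Scale to $\kappa=1$. By (2.3), $\tilde E\asymp\|\tilde u'\|^2$. The bounds on $N$, $v$, and $P-4$ follow from (2.12), and $|\tilde q(x)|\lesssim N\sqrt x$.

Next apply Lemma 2.1 to $\tilde q$ at a point $k$ of a fixed compact subset of $\Gamma$. Since $4\theta'\le|\tilde q|^2$,
$$\theta(x)-\tfrac12\arg k\geq\pi-\arg k-\tilde M/4\geq\delta/4 .$$
Thus $\tilde\mu_2$ does not vanish, and $\tilde r(x,k)=\tilde\mu_1/\tilde\mu_2$ is bounded. In view of (2.9), $k_0$ is simple and is the only zero in $\Gamma$. The Riccati equation for $\tilde r(x,k)$ gives
$$\tilde r(x,k)=-\int_x^\infty\exp\Big(ik(x'-x)+\frac k2\int_x^{x'}\bar{\tilde q}\tilde r\Big)\tilde q(x')\,dx'.$$
The inner integral is $O(\sqrt{x'-x})$. Therefore $|\tilde r(x,k)|\lesssim N\sqrt{1+x}$ and $\|\tilde r(\cdot,k)\|\lesssim1$. We insert the first bound back into the formula and use $|\tilde q-\tilde u|\lesssim N^3x^{5/2}$. We use the second bound in $\log\tilde a=-\frac k2\int\bar{\tilde q}\tilde r$. This gives
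$$\tilde r(k)=-\int_0^\infty e^{ikx}\tilde u\,dx+O(N^3),\qquad |\tilde a(k)|\asymp1. \tag{3.1}$$

Now (2.9) and the maximum principle bound $\eta$ and $\omega$. Also $c\ne0$, because $a$ and $b$ have no common zero. The identity $\tilde E=H+E+\frac14\eta^2-\operatorname{Re}(\bar c\omega_0)$ gives $N^2\asymp\eta^2+R$, which completes (i).

For (ii), note that $k_0=i+O(N^2)$. By (2.9) and (3.1), for $k$ near $i$,
$$(k^2-k_0^2)r(k)=c-(k+i)^2\int_0^\infty e^{ikx}f\,dx+O(N^3).$$
The value and the derivative at $k_0$ give $\int e^{-x}f=O(N^3)$ and $\omega_0=2\int xe^{-x}f+O(N^3)$. An integration by parts now shows that
$$\|\tilde u'\|^2=\tfrac14\eta^2-\operatorname{Re}(\bar c\omega_0)+\|f'\|^2+O(N^4),$$
that is,
$$H+E=\|f'\|^2-\tfrac1{16}\|\tilde u\|_{L^6}^6+O(N^4).$$
For small $N$ we have $\|f\|^2\le2\pi-2\delta$ and $\|\tilde u\|_{L^6}\le\|f\|_{L^6}+C\eta$. By (2.3), $H+E\geq C^{-1}\|f'\|^2-CN^4$. Since $N^2\lesssim\|f'\|^2+|E|+\eta^2$, (ii) follows. $\square$

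### 3.2 The motion of the zero

At admissible times, insert the decomposition of $r$ into (2.6). Put $\gamma=g-c$. The double pole, the simple pole, and the regular part give
$$\dot k_0=\tfrac i4\bar gc,\qquad \frac{\dot c}c=-ik_0^2+\frac{i\bar gc}{4k_0}+ik_0\bar g\omega_0, \tag{3.2}$$
$$\omega_t+ik^2\omega=i\gamma+\frac{i\bar g}2\Big[k\omega^2+2c\,\frac{k\omega-k_0\omega_0}{k^2-k_0^2}-\frac{c^2}{2k_0(k+k_0)^2}\Big]. \tag{3.3}$$
Since $4v\kappa=\kappa^2N^2-2E_+$, it follows that
$$\frac d{dt}\log\eta^2=4v\kappa+O(\kappa^{1/2}N|g|)\geq\tfrac12\kappa^2N^2-2E_+-C\frac{|g|^2}\kappa. \tag{3.4}$$

Fix $A_0=A_0(\delta)$ so large that $\kappa$ at least doubles whenever $P$ is multiplied by $A_0$.

**Lemma 3.2.** *Let $I=[t',t'']$ be an interval of admissible times with $P(t'')\le A_0P(t')$, scaled so that $\kappa(t')=1$. If $\bar N=\max_IN$ is small enough, then $N\asymp\bar N$ on $I$, $\int_I\eta^2\lesssim1$, and*
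$$\kappa^{-2}\Big|_{t'}^{t''}=-\frac12\int_I\eta^2+O(\bar N^{1/2}),\quad \log\eta^2\Big|_{t'}^{t''}=\int_IH+O(\bar N^{1/2}),\quad H\Big|_{t'}^{t''}=O(\bar N^{5/2}). \tag{3.5}$$

*Proof.* In this proof norms are taken in $L^2(I)$. We have $\kappa\asymp1$, and $\|g\|\lesssim1$ by (2.2). Let $\omega_*=|\omega_0|+|\partial_k\omega(k_0)|$.

Choose a fixed rectangle in $\Gamma$, symmetric about the imaginary axis, that contains all $k_0(t)$ well inside. On its boundary, $\omega_t+ik^2\omega=i\gamma+O(\bar N^2|g|)$. Multiply by $\bar\omega$, take real parts, and integrate over $I$. Since $|\operatorname{Im}k^2|\asymp|\operatorname{Re}k|$, this gives
$$|\operatorname{Re}k|\,\|\omega(k)\|\lesssim\|\gamma\|+\bar N.$$
Let $k_1,k_2$ be the points where the boundary meets the imaginary axis. Cauchy's formula for $(k-k_1)(k-k_2)\omega(k)$ yields
$$\|\omega_*\|\lesssim\|\gamma\|+\bar N. \tag{3.6}$$

From (3.2) and (3.3),
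$$\frac d{dt}(\bar c\omega_0)=i\bar c\gamma-\frac{i\bar gc|c|^2}{16k_0^3}+O\big(N^2(|g|+|c|)\omega_*\big). \tag{3.7}$$
From (2.2) and (3.2), $\frac d{dt}(P-4\kappa)=|\gamma|^2+\operatorname{Re}(\bar c\gamma)$. Subtract the imaginary part of (3.7) and integrate. Using $|P-4\kappa|\lesssim\bar N$, (3.6), and $\|c\|\le\|g\|+\|\gamma\|$, we get $\|\gamma\|^2\lesssim\bar N+\bar N^2(1+\|\gamma\|)^2$. Hence $\|\gamma\|+\|\omega_*\|\lesssim\bar N^{1/2}$ and $\|c\|\lesssim1$. It follows that
$$\Xi:=(|g|+|c|)(|\gamma|+\omega_*+N^2|c|)\quad\text{satisfies}\quad\int_I\Xi\lesssim\bar N^{1/2}.$$

Put $B=\kappa^2\eta^2/4$ and $V=4v+\operatorname{Re}(\bar c\omega_0)$, so that $H=\kappa V-B$. Since $4\dot v=-\operatorname{Re}(i\bar c\gamma)$, equations (3.2) and (3.7) give
$$\dot\kappa/\kappa=B+O(\Xi),\qquad \tfrac d{dt}\log\eta^2=H+O(\Xi),\qquad \kappa\dot V=B^2+O(N^2\Xi).$$
The first two of these yield the first two formulas in (3.5). The third formula follows from the cancellation
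$$\dot H=B(H+B)+B^2-B(2B+H)+O(N^2\Xi)=O(N^2\Xi).$$
Finally, $\kappa V+2E_+\asymp N^2$ by Proposition 3.1(ii), and its derivative is $O(N^2(B+\Xi))$. Gronwall's inequality gives $N\asymp\bar N$. $\square$

**Proposition 3.3.** *Suppose that $E\le0$ or $T<\infty$. Then $T<\infty$ and $P(t)\to\infty$. For $t$ near $T$, the solution is admissible and*
$$R\lesssim\eta^{5/2},\qquad \lambda:=2\kappa\sqrt{T-t}\asymp\eta^{-1},\qquad \lambda^2\eta^2=8+O(\eta^{1/2}),\qquad \lambda\lesssim|\log(T-t)|^2. \tag{3.8}$$

*Proof.* If $T<\infty$, then $P\to\infty$ by (2.4). If $E\le0$, then (2.4) shows that $q$ is admissible at all times. Suppose in this case that $P$ is bounded. Then $T=\infty$, $g\in L^2(0,\infty)$, and $\kappa$ is bounded above and below. By (3.4), $\eta$ is bounded below, and a second use of (3.4) gives $\eta\to\infty$. This contradicts $\eta\lesssim1$. So $P\to\infty$ in both cases.

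Divide the late times into blocks $I_n=[t_n,t_{n+1}]$ with $P(t_{n+1})=A_0P(t_n)$. A subscript $n$ denotes the value at $t_n$. Note that $E_+|I_n|\to0$. Call a block *small* if $N\le N_0$ on it, where $N_0=N_0(\delta)$ is sufficiently small, and *large* otherwise.

On a small block, Proposition 3.1(ii) gives $H\geq-2E_+-C\kappa^2\eta^4$. Hence (3.5) implies, for large $n$,
$$\eta\geq0.9\,\eta_n\ \text{ on }I_n,\qquad R_{n+1}\le\tfrac14R_n+C(\eta_n^2+R_n)^{5/4}\le\tfrac12R_n+C\eta_n^{5/2}.$$
Thus $R_{n+1}\eta_{n+1}^{-5/2}\le\frac23R_n\eta_n^{-5/2}+C$.

On a large block, $N\gtrsim1$ throughout, by continuity and Lemma 3.2. Scale to $\kappa_n=1$. Then (3.4) gives
$$\log\eta^2(t'')-\log\eta^2(t')\geq C^{-1}(t''-t')-C,\qquad t'<t''\text{ in }I_n. \tag{3.9}$$
In particular, $\int_{I_n}\eta^2\lesssim\eta_{n+1}^2$. Since $\kappa$ doubles, (3.2) forces $\int_{I_n}\eta^2\gtrsim1$. Hence $\eta_{n+1}\gtrsim1$, $|I_n|\gtrsim1$, and $R_{n+1}\lesssim\eta_{n+1}^{5/2}$.

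The two cases together show that $R_n\lesssim\eta_n^{5/2}$ for all large $n$, and that $\eta_{n+l}\gtrsim0.9^l\eta_n$. On a large block it follows that $\eta_n\gtrsim1$, and (3.9) gives $\eta\asymp1$ and $\kappa_n^2|I_n|\asymp1$. On a small block, the first formula in (3.5) gives $\kappa_n^2\eta_n^2|I_n|\asymp1$. The third gives $R\lesssim\eta^{5/2}$, and then the second gives $\eta/\eta_n=1+O(\eta_n^{1/2})$.

These three conclusions therefore hold on every late block. So does
$$2\kappa^{-2}\eta^{-2}\Big|_{t''}^{t'}=t''-t'+O(\kappa_n^{-2}\eta_n^{-3/2}),\qquad t',t''\in I_n,$$
which follows from (3.5) on small blocks and is trivial on large ones. Since $\kappa_{n+l}\geq2^l\kappa_n$, both the lengths $|I_n|$ and the errors sum geometrically. This proves $T<\infty$ and the first three statements in (3.8).

Finally, $|\eta_{n+1}^{-1/2}-\eta_n^{-1/2}|\lesssim1$. So $\eta_n^{-1}\lesssim n^2$ and $T-t_n\le3^{-n}$ for large $n$, which proves the last statement. $\square$

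### 3.3 The shape of the solution

Let $Q(x)=2(\cosh2x)^{-1/2}$. Then $\int Q^2=2\pi$, $\int Q^4=16$, and $\int Q^6=16\pi$. In the next two lemmas $t$ is near $T$ and we scale to $\kappa=1$.

**Lemma 3.4.** *Let $\eta$ be small. Put $L=\log(1/\eta)$ and $X=L+\frac12\log32$. Then:*

*(i) $\rho=Q(x-X)^2(1+O(\eta^{1/2}L))$ on $[L/2,3L/2]$, and $\rho\lesssim\eta$ elsewhere.*

*(ii) $\int_0^{3L}\rho=2\pi+\frac12\eta^2+O(\eta^{9/4})$, $\ \int_0^{3L}|j|\lesssim\eta$, and $\int_0^{3L}xp=4X+O(\eta^{1/4})$.*

*(iii) $\rho\lesssim\eta^{5/2}x$ for $x\geq3L$, and $\int_{3L}^\infty(|u'|^2+\rho^3)\lesssim\eta^{5/2}L$.*

*Proof.* By (3.8) and Proposition 3.1, $N\asymp\eta$ and $\|f'\|+|\omega_0|\lesssim\eta^{5/4}$. Therefore
$$|w|\le\eta xe^{-x}+C\eta^{5/4}\sqrt x,\qquad |w|^2\lesssim\eta^{5/4},\qquad 4v=\tfrac14\eta^2+O(\eta^{9/4}). \tag{3.10}$$

On $[0,L/2]$, equation (2.10) gives $|\Sigma|\lesssim\eta e^x$. By (2.7), the functions $\vartheta$, $\sigma-1$, and $\chi$ are then $O(\eta)$. Integrating (2.10) once more and using $\int e^{-x}\tilde u=c/4+O(\eta^3)$, we find
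$$|S(L/2)|=\tfrac12\eta^{1/2}\big(1+O(\eta^{1/2}L)\big).$$
By (2.8), $|S|=Q(y)(1+O(\eta^2))$. Hence $y(L/2)=X-L/2+O(\eta^{1/2}L)$.

On $[L/2,3L/2]$ we have $y'=-1+O(\eta/|S|)$. A continuity argument gives $|S|\gtrsim\eta^{1/2}$ and $y=X-x+O(\eta^{1/2}L)$ there.

Beyond $3L/2$ we have $\sigma\le-\frac12$ as long as $|S|$ is small, and then $|S|'\le-\frac12|S|+3|w|$. Hence $|S|\lesssim\eta^{1/2}$ for $x\geq3L/2$, and $|S|\lesssim\eta^{5/4}\sqrt x$ for $x\geq3L$. Since $q=S+w$, this proves (i) and the first part of (iii).

By (2.7),
$$\int_0^{3L}\rho=\int_0^{3L}\tilde\rho+4(\pi-\varphi)+O(|S(3L)|^2).$$
The integral on the right is $\frac14\eta^2+O(\eta^{9/4})$, and $4(\pi-\varphi)=2\pi+4v+O(v^3)$. This gives the mass in (ii). By (2.10), $u'-\sigma u=O(\eta)$ in $L^2(0,3L)$, which bounds $\int_0^{3L}|j|$. The last formula in (ii) then follows from (i).

Finally, (2.11) gives $\int_{3L}^\infty e\le C\eta^{5/2}L$. Extend $u|_{[3L,\infty)}$ to the left by $u(3L)e^{x-3L}$. The extension has mass at most $2\pi-3\delta$, so (2.3) completes the proof of (iii). $\square$

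**Lemma 3.5.** *For each $\eta_0>0$ there is $x_0=x_0(\delta,\eta_0)$ such that $\eta\geq\eta_0$ implies $\int_0^{x_0}\rho\geq2\pi-2\delta$.*

*Proof.* Otherwise there are admissible potentials $q_n$ with $\kappa=1$, $\eta\geq\eta_0$, and $\int_0^n|q_n|^2<2\pi-2\delta$. They are bounded in $H^1$. Along a subsequence the zeros converge to some $k_0$, and $q_n$ converges locally uniformly to a potential of mass at most $2\pi-2\delta$.

The Jost solutions at the zeros are uniformly bounded. By (2.9) and (3.1), they satisfy $|\mu_1(0)|\gtrsim\eta_0$. A further subsequence therefore converges to a nonzero bounded solution of the system in (2.5) with $\mu_2(0)=0$. By constancy of the Wronskian of the $x$-part, this is a multiple of the Jost solution, so $a(k_0)=0$ for the limit potential. By (2.12) its mass is at least $2\pi-\delta$, a contradiction. $\square$

## 4 A monotonicity formula

Assume that $T<\infty$, and introduce self-similar variables by
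$$\ell=2\sqrt{T-t},\qquad z=x/\ell,\qquad \tau=-\tfrac14\log(T-t),\qquad U(z,\tau)=\ell^{1/2}u(x,t).$$
From now on $\rho,j,p,e$ denote the densities of $U$, and $\tau$ is so large that (3.8) holds. We have $\lambda=\kappa\ell\gtrsim1$ and $\|U_z\|\lesssim\lambda$. Our aim is to show that $\lambda^2\sim\frac2\pi\log\tau$.

### 4.1 The functional

For a large parameter $K$, define $h$ by
$$\frac1{h(z)}=\frac1{\sqrt\pi}\int_0^\infty\frac{e^{K^2\arctan s-z^2s}}{\sqrt{s(1+s^2)}}\,ds,\qquad z\geq0, \tag{4.1}$$
and put
$$\nu=h'/2h,\qquad \Psi=z-h,\qquad \Phi=\tfrac12K^2-h\Psi.$$
The function $1/h$ is the squared modulus of an outgoing solution of $W''=(K^2-z^2)W$. The next lemma is proved in appendix B.

**Lemma 4.1.** *For large $K$, the function $h$ is smooth on $[0,\infty)$, $h'\geq0$, and:*

*(i) $\nu^2-\nu'=K^2-z^2+h^2$.*

*(ii) $\log h(0)=-\frac\pi2K^2+O(\log K)$, and $|\nu-\sqrt{K^2-z^2}|\le1$ for $z\le K/2$.*

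*(iii) $h=\sqrt{z^2-K^2}\,(1+O(z^{-4}))$ for $z\geq1.1K$, and this formula may be differentiated.*

*(iv) $zh'-h\geq\frac1{10}\min(1,K^2/z^2)\,zh'$ for $z\geq1/K$.*

*(v) $\Psi^2\lesssim\Phi\asymp K^2\min(1,K^2/z^2)$.*

Define
$$G_K(\tau)=\tfrac12\ell^2E+\int_0^\infty(\Psi p+\Phi\rho)\,dz .$$
For fixed $K$ all weights occurring below are bounded. The laws (2.1) become
$$\frac d{d\tau}\int\Phi\rho=2\int\Phi'(j+z\rho),$$
$$\frac d{d\tau}\int\Psi p=\int\big[2(z\Psi'-\Psi)p+2\Psi'e-\tfrac12\Psi'''\rho\big]+\Psi(0)|U_z(0,\tau)|^2 .$$
The boundary term is nonpositive. The term $2\int e=2\ell^2E$ cancels the derivative of $\frac12\ell^2E$. The remaining terms that are quadratic in $U$ add up to
$$-\int\big[2h'|U_z+i\Psi U|^2+(2zh-2h^2h'-\tfrac12h''')\rho\big].$$
The derivative of Lemma 4.1(i) shows that the coefficient of $\rho$ equals $2h'\nu^2-2(h'\nu)'$. An integration by parts therefore completes the square. With $\mathcal DU=U_z+(\nu+i\Psi)U$, we obtain
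$$\frac{dG_K}{d\tau}\le-D_K,\qquad D_K=\int_0^\infty\Big[2h'|\mathcal DU|^2+\tfrac12(zh'-h)\rho^2-\tfrac18h'\rho^3\Big]dz. \tag{4.2}$$
Note that $|\mathcal DU|\geq\big||U|_z+\nu|U|\big|$ almost everywhere.

### 4.2 Lower bounds for the dissipation

Fix a small $\eta_0=\eta_0(\delta)$. We define a point $z_1$ marking the edge of the soliton.

If $\eta\le\eta_0$, let $z_1=3L/\lambda\le1$.

If $\eta>\eta_0$, then $U$ is bounded in $H^1_0$, and Lemma 3.5 provides a point $z\asymp1$ where $\rho\gtrsim1$. For a sufficiently small fixed $\epsilon_1\le\frac1{10}$, let $z_1$ be the largest point with $\rho(z_1)=\epsilon_1z_1$. Then $z_1\asymp1$.

In both cases, Lemmas 3.4 and 3.5 give, for large $K$,
$$\rho\le\min(z/10,C)\ \text{ for }z\geq z_1,\qquad \int_K^\infty\rho\le2\pi-2\delta. \tag{4.3}$$
Put $z_2=\max(z_1,1/K)$. By Lemma 4.1(ii), $h(z_2)\le e^{-\pi K^2/2+CK}$.

**Lemma 4.2.** *For large $K$,*
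$$D_K\geq\frac14\int_{z_2}^\infty(zh'-h)\rho^2-CK\lambda^2h(z_2). \tag{4.4}$$
*Moreover, given $\epsilon>0$, if $K\geq K(\epsilon)$ and $\lambda\le(1-\epsilon)K$, then $D_K\geq h(0)$.*

*Proof.* Let $Z=K^{3/2}$. By (4.3) and Lemma 4.1(iv),
$$h'\rho^3\le(zh'-h)\rho^2\quad\text{on }[z_2,2Z].$$
Let $z_0$ minimize $\rho$ on $[Z,2Z]$. For $z\geq z_0$ set
$$\phi_0=|U(z_0)|\sqrt{h(z_0)/h},\qquad \phi_1=(|U|-\phi_0)_+ .$$
Then $\phi_0'+\nu\phi_0=0$, $\phi_1(z_0)=0$, and $\|\phi_1\|^2\le2\pi-2\delta$. In this region Lemma 4.1(iii) gives $h'=1+O(1/K)$ and $\nu'\le0$. Hence
$$\int_{z_0}^\infty|\mathcal DU|^2\geq\int_{z_0}^\infty(\phi_1'+\nu\phi_1)^2\geq\|\phi_1'\|^2.$$
Since $|U|\le\phi_0+\phi_1$, the first inequality in (2.3) yields
$$\frac18\int_{z_0}^\infty h'\rho^3\le2\int_{z_0}^\infty h'|\mathcal DU|^2+Cz_0\rho(z_0)^3.$$
The last term is at most $C\int_Z^{2Z}\rho^3\le CK^{-1/2}\int_Z^{2Z}(zh'-h)\rho^2$. So the part of $D_K$ coming from $[z_2,\infty)$ is at least the first term in (4.4). On $[0,z_2]$ we use $\nu\lesssim K$ and $\int(\rho^2+\rho^3)\lesssim\lambda^2$. This proves (4.4).

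For the second statement, suppose first that $\eta>\eta_0$. By Hölder continuity, $\rho\gtrsim1$ on an interval of fixed length to the right of $z_1=z_2$. The integral in (4.4) is then at least $C^{-1}e^{K/C}h(z_1)$, and the claim follows.

Suppose next that $\eta\le\eta_0$ and $\lambda\le(1-\epsilon)K$. Again $z_2=z_1$, and $|\nu-K|\le2$ on $[0,z_1]$. Put $F=\sqrt h\,|U|$. By what was just proved,
$$D_K\geq\int_0^{z_1}\big(4\nu F'^2-\tfrac14\nu\rho^2F^2\big)-\tfrac12\int_0^{1/K}\rho F^2 .$$
Let $J=\int_0^{z_1}F'^2$, so that $F(z)^2\le zJ$. Put $z_-=L/2\lambda$ and $z_+=3L/2\lambda$, and note that $z_->1/K$. Outside $[z_-,z_+]$ we have $\rho\lesssim1$, so the negative terms there are $O((Kz_1^2+K^{-2})J)$.

On $[z_-,z_+]$, Lemma 3.4(i) gives
$$\rho\asymp\lambda e^{-2|\lambda z-L|},\qquad F(z)^2\lesssim e^{-2\epsilon'\lambda(z_+-z)}F(z_+)^2,\qquad \epsilon'=\min\Big(1,\frac{K-2}\lambda-1\Big).$$
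Therefore
$$\int_{z_-}^{z_+}\rho^2F^2\lesssim\lambda e^{-\epsilon'L}F(z_+)^2\lesssim Le^{-\epsilon'L}J .$$
If $\lambda\le K/3$, then $\epsilon'=1$, and $Le^{-L}$ is small by the choice of $\eta_0$. Otherwise $\epsilon'\geq\epsilon/2$ and $L\geq\log K-C$, so $Le^{-\epsilon'L}$ is small for $K\geq K(\epsilon)$. In either case
$$D_K\geq KJ\geq KF(z_+)^2\geq h(0),$$
because $\rho(z_+)\asymp\lambda\eta\asymp1$. $\square$

### 4.3 The value of the functional

Let
$$\mathcal F(x)=4\log x+2x^{-2},\qquad m_K=\int_{z_1}^\infty\Phi\rho .$$
As a function of $\log x$, $\mathcal F$ is strictly convex, and its minimum is at $x=1$.

**Lemma 4.3.** *If $\eta\le\eta_0$ and $\lambda\le e^{K^2/2}$, then for some $\varsigma\in[0,2]$,*
$$G_K=\pi K^2+4\log2K+\mathcal F(\lambda/K)+\varsigma m_K+O\big(\lambda^{-1/4}(1+K^2/\lambda^2)+e^{-K^2/2}\big). \tag{4.5}$$
*Moreover, $m_K\lesssim K^4\lambda^{-1/4}$.*

*Proof.* On $[0,z_1]$ we have $h\le e^{-K^2}$. Up to the stated error, Lemma 3.4(ii) and (3.8) show that this interval contributes
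$$4X+\tfrac12K^2(2\pi+\tfrac12\eta^2),\quad\text{that is,}\quad 4\log2\lambda+\pi K^2+2K^2/\lambda^2 .$$
Also $\ell^2|E|\le\lambda^2R\lesssim\lambda^{-1/2}$. In the present variables, Lemma 3.4(iii) gives
$$\rho\lesssim\lambda^{-1/2}z\quad(z\geq z_1),\qquad \int_{z_1}^\infty(|U_z|^2+\rho^3)\lesssim\lambda^{-1/4}. \tag{4.6}$$
Since $\Psi^2\lesssim\Phi$, the Cauchy–Schwarz inequality yields $|\int_{z_1}^\infty\Psi p|\le m_K+C\lambda^{-1/4}$. This proves (4.5). The bound on $m_K$ follows from $\Phi\lesssim K^4/z^2$, (4.6), and Hardy's inequality. $\square$

## 5 The log-log law

**Theorem 5.1.** *Let $q_0\in H^1(\mathbb R^+)$ satisfy $q_0(0)=0$ and $0<\|q_0\|^2<4\pi$. Let $q$ be the solution of (1.1) with $q(x,0)=q_0(x)$ and $q(0,t)=0$, and let $[0,T)$ be its maximal interval of existence.*

*(a) If $E\le0$, then $T<\infty$.*

*(b) Suppose that $T<\infty$, with $E$ of either sign, and put $\mathcal L=\log|\log(T-t)|$. Then, as $t\uparrow T$,*
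$$\|q_x(\cdot,t)\|^2\sim\frac{5\mathcal L}{T-t},\qquad \int_0^t|g_1|^2dt'\sim\sqrt{\frac{8\mathcal L}{\pi(T-t)}} .$$

*(c) In the situation of (b), for $t$ near $T$, the function $a(\cdot,t)$ has exactly one zero $v+i\kappa$ with $v\geq0$ and $\kappa>0$. This zero is simple, and*
$$\kappa^2\sim\frac{\mathcal L}{2\pi(T-t)},\qquad \frac v\kappa\sim\frac\pi{4\mathcal L},$$
$$\sup_{x\geq0}\Big|\kappa^{-1/2}|q(x,t)|-Q\Big(\kappa x-\frac12\log\frac{8\mathcal L}\pi\Big)\Big|\to0 .$$

Data with $E<0$ form an open set and occur at every mass $M\in(2\pi,4\pi)$. For example, take $u$ close to $\sqrt{M/2\pi}\,Q(x-x_0)$, cut off near the origin, with $x_0$ large.

*Proof.* Part (a) is contained in Proposition 3.3. Assume $T<\infty$ and put $\Lambda(\tau)=(\frac2\pi\log\tau)^{1/2}$. We show in three steps that $\lambda\sim\Lambda$.

*Proof that $\lambda\lesssim(\log\tau)^8$.* Fix $\tau_0$ beyond which the preceding results hold. Given a much larger $\tau$, take $K^2=10\log\tau$. By (3.8), $\lambda\lesssim\tau^2$ on $[\tau_0,\tau]$. By (4.2) and (4.4), $G_K$ therefore increases by at most $1$ over any subinterval.

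Suppose that $\lambda(\tau)>K^{16}$. By continuity, $\lambda(\tau')=K^{16}$ for some $\tau'\in(\tau_0,\tau)$. At that time $m_K\lesssim1$. Comparing (4.5) at $\tau'$ and $\tau$, we get
$$\mathcal F(\lambda(\tau)/K)\le\mathcal F(K^{15})+C.$$
Hence $\lambda(\tau)\lesssim K^{16}$, as claimed.

*Construction of good times.* Fix a small $\epsilon>0$. We claim that for every large $\tau$ there is a time $\tau^*\in[\tau/2,\tau]$ with
$$\lambda(\tau^*)\geq(1-\epsilon)^2\Lambda(\tau),\qquad m_{K'}(\tau^*)=o(1)\ \text{ uniformly for }\Lambda(\tau)\le K'\le2\Lambda(\tau). \tag{5.1}$$

Take $K=(1-\epsilon)\Lambda(\tau)$. By the first step, $|G_K|\lesssim K^2+K\lambda\lesssim K^{17}$ on $[\tau/2,\tau]$. By (4.2) there is a time $\tau^*$ in this interval with $D_K\le CK^{17}/\tau$. On the other hand,
$$h(0)=\tau^{-(1-\epsilon)^2}K^{O(1)}.$$
So $D_K(\tau^*)<h(0)$, and Lemma 4.2 gives the first statement in (5.1).

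At the time $\tau^*$ we now have $z_2\lesssim K^{-1}\log K$. By (4.4) and Lemma 4.1(ii), there is a constant $C_1$ such that $z_2\le C_1K^{-1}\log K$ and
$$\int_{z_2}^\infty(zh'-h)\rho^2\le K^{C_1}h(0).$$
Let $z_3=(C_1+7)K^{-1}\log K$. For $z\geq z_3$ we have $zh'\geq h\geq K^{C_1+7}h(0)$. Lemma 4.1(iv) and then the Cauchy–Schwarz inequality give
$$\int_{z_3}^\infty\min(1,K^2/z^2)\rho^2\lesssim K^{-7},\qquad \int_{z_3}^\infty\min(1,K^2/z^2)\rho\lesssim K^{-3}.$$
By (4.6), $\int_{z_1}^{z_3}\rho\lesssim\lambda^{-1/2}z_3^2=o(K^{-2})$. In view of Lemma 4.1(v), this proves (5.1).

*Proof that $\lambda\sim\Lambda$.* Define $\tau_n$ by $\Lambda(\tau_n)=\Lambda_n:=(1+\epsilon)^n$, and let $\tau_n^*$ be the corresponding good times. Put
$$x_n=\lambda(\tau_n^*)/\Lambda_{n+2}.$$
By (5.1), $x_n\geq1-4\epsilon$.

Take $K=\Lambda_{n+2}$. Then $e^{-\pi K^2/2}=\tau_{n+1}^{-(1+\epsilon)^2}$. By (4.4) and the first step, $G_K$ increases by at most $o(1)$ on subintervals of $[\tau_n^*,\tau_{n+1}^*]$. Since $m_K\geq0$ always and $m_K(\tau_n^*)=o(1)$, Lemma 4.3 gives
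$$\mathcal F\big(\lambda(\tau)/\Lambda_{n+2}\big)\le\mathcal F(x_n)+o(1) \tag{5.2}$$
for all $\tau\in[\tau_n^*,\tau_{n+1}^*]$ at which $\lambda(\tau)\geq\Lambda_{n+2}/2$.

This applies at $\tau=\tau_{n+1}^*$. For small $\epsilon$ and large $n$, the shape of $\mathcal F$ then implies
$$(1+\epsilon)x_{n+1}\le\max\big\{(1+o(1))x_n,\ 1+5\epsilon\big\}.$$
Thus $x_n$ decreases geometrically while it exceeds $1+5\epsilon$, and it cannot return above that value. So $|x_n-1|\le5\epsilon$ for all large $n$. By (5.2) and the continuity of $\lambda$,
$$|\lambda(\tau)/\Lambda_{n+2}-1|\le6\epsilon\quad\text{on }[\tau_n^*,\tau_{n+1}^*].$$
On the same interval $\Lambda(\tau)/\Lambda_{n+2}=1+O(\epsilon)$. Since $\epsilon$ is arbitrary, $\lambda\sim\Lambda$.

*Proof of (b) and (c).* We have shown that $\lambda^2=4\kappa^2(T-t)\sim2\mathcal L/\pi$, which is the formula for $\kappa$. By (3.8), $\eta^2\sim4\pi/\mathcal L$. Then (3.10) gives $v/\kappa\sim\eta^2/16\sim\pi/(4\mathcal L)$.

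By (2.12), every zero of $a$ has argument at least $\delta$. So uniqueness and simplicity follow from Proposition 3.1. Since $X=\frac12\log(8\mathcal L/\pi)+o(1)$, Lemma 3.4(i) gives the profile.

Equation (2.2) and $P=4\kappa(1+O(\eta))$ give the formula for $\int_0^t|g_1|^2$. Finally, in the original variables,
$$\|q_x\|^2=E+\frac58\int\rho^3+\frac32\int\rho j .$$
By Lemma 3.4, the right-hand side is $(10\pi+o(1))\kappa^2$. This completes the proof. $\square$

## Appendix A. The transformed densities

We verify (2.11). Put $s=|S|^2$, $W=e^{i\vartheta}\tilde u'$, and $\bar\Sigma W=X_1+iX_2$. By (2.10),
$$u'=(\sigma-i\chi)\Sigma+(2\sigma+i\theta')e^{i\vartheta}\tilde u+W. \tag{A.1}$$
Equations (2.7) and (2.10) give $\rho=\tilde\rho+4\theta'$ and
$$4\theta'=s+2\alpha,\qquad \sigma'=(2v-\tfrac12s)\theta',\qquad s'=8\sigma\theta',$$
$$\alpha'=X_1+\sigma\alpha-(\chi+\theta')\beta+2\sigma\tilde\rho,\qquad \beta'=X_2+\sigma\beta+(\chi+\theta')\alpha .$$
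From $\alpha+i\beta=\bar\Sigma e^{i\vartheta}\tilde u$ we also have the algebraic relations
$$s\tilde\rho=\alpha^2+\beta^2,\qquad s\tilde j=\alpha X_2-\beta X_1,\qquad \alpha\tilde j=\tilde\rho X_2-\tfrac12\beta\tilde\rho' .$$

By (A.1),
$$j-\tilde j=\beta'+(\tilde\rho-4\chi)\theta'.$$
Adding $\frac14(\rho^2-\tilde\rho^2)=(s+2\alpha+2\tilde\rho)\theta'$ gives
$$p-\tilde p=\beta'+(s-4v)\theta'=(\beta-2\sigma)'.$$

For the energy, expand $|u'|^2$ using (A.1), and eliminate $\theta'\tilde j$ by the algebraic relations. The result is
$$\begin{aligned}e-\tilde e={}&(X_1+\tilde\rho')(2\sigma-\tfrac12\beta)-X_2\big(2v+\tfrac12(\alpha+\tilde\rho)\big)+\sigma^2(s+4\alpha+4\tilde\rho)-2\sigma\beta(\theta'+2\chi)\\&+\chi^2s-2\alpha\chi\theta'-\tfrac34\tilde\rho^2\theta'-2\tilde\rho\theta'^2-4\theta'^3 .\end{aligned}$$
The derivative of the bracket in (2.11) consists of the same first line, together with
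$$(\chi+\theta')(2\tilde\rho\theta'-2\alpha\chi)+\theta'\big[(2v+\alpha)^2+2\tilde\rho(2v+\alpha)-4\tilde\rho\theta'-4\theta'^2\big].$$
This equals the second line, because $s=4\theta'-2\alpha$ and $2\chi=2v+\alpha+\frac32\tilde\rho$.

## Appendix B. The weight function

We prove Lemma 4.1. Formula (4.1) is an analogue of Nicholson's integral for Bessel functions, and we derive all we need from it directly. Let $Y=1/h$, and let $\langle\cdot\rangle$ denote the average with respect to the normalized integrand in (4.1). Then $\nu=z\langle s\rangle>0$ for $z>0$. The function $\nu/z$ is decreasing, since its derivative is $-2z$ times a variance.

*Proof of (iii).* Apart from the factor $\pi^{-1/2}$, the integrand equals
$$s^{-1/2}e^{-(z^2-K^2)s}\big(1+O(s^2+K^2s^3)\big),$$
with an error factor independent of $z$. For $z\geq1.1K$ we have $z^2-K^2\asymp z^2$. Integration gives (iii), and differentiation under the integral gives the derivatives.

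*Proof of (i).* Multiply the integrand by $s^3+s$ and integrate its $s$-derivative. This gives
$$\big\langle\tfrac12(3s^2+1)+K^2s-z^2(s^3+s)\big\rangle=0,$$
which is the linear equation $Y'''=4(K^2-z^2)Y'-4zY$. In particular, $Y$ is smooth up to $z=0$. The equation shows that
$$2YY''-Y'^2-4(K^2-z^2)Y^2$$
is constant. By (iii) the constant is $4$, and this is (i).

*Proof of (ii).* The estimate for $h(0)$ follows by using $\arctan s\le\pi/2$ for one bound and restricting to $s\geq K^2$ for the other. Restricting instead to $\frac12\le s\le1$ shows that $h\le1$ for $z\le3K/4$. By (i), on this interval $\Delta=\nu-\sqrt{K^2-z^2}$ satisfies
$$\Delta'=\big(\nu+\sqrt{K^2-z^2}\big)\Delta+O(1).$$
If $\Delta\geq1$ at a point $z\le K/2$, then $\Delta'\geq\Delta^2$ from there on, and $\nu$ becomes infinite. If $\Delta\le-1$ at such a point, then $|\Delta|$ grows exponentially, and $\nu$ becomes negative before $3K/4$. Both are impossible.

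*Proof of (iv).* We have $zh'-h=zh'\,(1-1/(2\nu z))$. On $[1/K,K/2]$, (ii) gives $2\nu z\geq1.7$. On $[K/2,1.1K]$, the monotonicity of $\nu/z$ and (iii) at $1.1K$ give
$$2\nu z\geq(1-o(1))\frac{z^2}{0.21K^2}\geq1.18.$$
For $z\geq1.1K$, (iii) gives $1-1/(2\nu z)=K^2/z^2+O(z^{-4})$.

*Proof of (v).* For $z\le1.1K$ we have $0<h\le K/2$. Hence $|\Psi|\lesssim K$ and $-K^2/4\le h\Psi\le z^2/4\le0.31K^2$, so $\Phi\asymp K^2$. For $z\geq1.1K$, (iii) gives $\Psi\asymp K^2/z$ and
$$2\Phi=\Psi^2+K^2+h^2-z^2=\Psi^2+O(z^{-2}).\qquad\square$$
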